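\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\lip}{\operatorname{Lip}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\Fill}{\operatorname{Fillvol}}
\newcommand{\cur}[1]{[\![#1]\!]}
\newcommand{\rstr}{\:\mbox{\rule{0.1ex}{1.2ex}\rule{1.1ex}{0.1ex}}\:}

\begin{document}

\title[Flat convergence without cone type inequalities]{Flat convergence for integral currents without cone type inequalities}
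\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Wenger \cite{We2} proved that weak and flat convergence agree for bounded sequences of integral currents in a complete quasiconvex metric space admitting local cone type inequalities. In this paper we remove the cone type inequalities from his theorem. For $k$-dimensional currents it suffices to have isoperimetric inequalities for small cycles of dimensions $1,\dots,k$ whose exponents have product larger than $k$. The Euclidean exponents have product $k+1$, and the threshold $k$ is optimal. Lipschitz $k$-connectedness suffices as well. Nothing is assumed about the dimension or the compactness of the space. The underlying estimates also answer two questions raised by Basso, Wenger and Young \cite{BWY}.

\subsection{Statement of the main results}
Let $X$ be a complete metric space and let $\I_k(X)$ be the group of $k$-dimensional integral currents in $X$ in the sense of Ambrosio and Kirchheim \cite{AK}. The flat norm and the filling volume of $T\in\I_k(X)$ are
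\begin{align*}
 \mathcal F(T)&:=\inf\{\M(R)+\M(S): T=R+\partial S,\ R\in\I_k(X),\ S\in\I_{k+1}(X)\},\\
 \Fill_X(T)&:=\inf\{\M(S): T=\partial S,\ S\in\I_{k+1}(X)\}.
\end{align*}
A sequence $(T_m)$ is called bounded if $\sup_m[\M(T_m)+\M(\partial T_m)]<\infty$. Weak convergence means pointwise convergence of functionals.

\begin{defn}
In each of the following conditions $C$ and $\delta$ are suitable positive constants.
\begin{enumerate}
 \item $X$ is quasiconvex if any $x,y\in X$ with $d(x,y)\leq\delta$ are joined by a curve of length at most $Cd(x,y)$.
 \item $X$ admits a local isoperimetric inequality with exponent $\alpha$ for $\I_j(X)$ if $\Fill_X(T)\leq C\M(T)^\alpha$ for all cycles $T\in\I_j(X)$ with $\M(T)\leq\delta$. The inequality is of Euclidean type if $\alpha=\frac{j+1}{j}$.
 \item $X$ is locally Lipschitz $k$-connected if, for $0\leq j\leq k$ and $\lambda\leq\delta$, every $\lambda$-Lipschitz map $S^j\to X$ has a $C\lambda$-Lipschitz extension to the unit ball of $\R^{j+1}$.
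\end{enumerate}
A condition is said to hold globally if one can take $\delta=\infty$.
\end{defn}

\begin{thm}\label{thm:main}
Let $X$ be a complete metric space and $k\geq1$. Suppose that one of the following holds:
\begin{enumerate}
 \item[(a)] $X$ is quasiconvex and admits, for $j=1,\dots,k$, a local isoperimetric inequality for $\I_j(X)$ with exponent $\alpha_j\in(0,\frac{j+1}{j}]$, where
 \begin{equation*}
  \alpha_1\alpha_2\cdots\alpha_k>k;
 \end{equation*}
 \item[(b)] $X$ is locally Lipschitz $k$-connected.
\end{enumerate}
Then a bounded sequence $(T_m)\subset\I_k(X)$ converges weakly to $T\in\I_k(X)$ if and only if $\mathcal F(T-T_m)\to0$. If the $T_m$ are cycles, this is also equivalent to $\Fill_X(T-T_m)\to0$.
\end{thm}

In \cite[Theorem 1.4]{We2} the same conclusion is obtained for quasiconvex spaces in which all cycles of dimension $1,\dots,k$ and of small diameter satisfy the cone type inequality
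\begin{equation*}
 \Fill_X(T)\leq C\diam(\spt T)\M(T).
\end{equation*}
By \cite[Theorem 5.6]{We2}, such spaces satisfy (a) with the Euclidean exponents. Goldhirsch and Lang \cite[Section 4]{GL} gave a uniform version for proper spaces, again under cone type inequalities. Basso, Wenger and Young \cite{BWY} derived cone type inequalities from the global form of (b), or of (a) with the Euclidean exponents, provided that $X$ has finite Nagata dimension. Theorem~\ref{thm:log} below shows that this route to Theorem~\ref{thm:main} is closed in general. Our proof uses Wenger's theorem for Banach spaces.

The lower bound for the product in (a) cannot be relaxed in any dimension.

\begin{thm}\label{thm:sharp}
Let $k\geq1$ and let $\alpha_j\in(0,\frac{j+1}{j}]$, $j=1,\dots,k$, satisfy $\alpha_1\cdots\alpha_k\leq k$ and $\alpha_j=\frac{j+1}{j}$ for $j\leq k-2$. Then there is a compact geodesic space $X$, admitting a local isoperimetric inequality with exponent $\alpha_j$ for $\I_j(X)$, $j=1,\dots,k$, and a bounded sequence of cycles $T_m\in\I_k(X)$ which converges weakly to $0$ although $\liminf\mathcal F(T_m)>0$.
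\end{thm}

For $k\leq 2$ the two theorems thus decide every choice of exponents in the given range. For $k\geq3$ we do not decide the case in which the product is at most $k$ and one of $\alpha_1,\dots,\alpha_{k-2}$ is not Euclidean.

Theorem~\ref{thm:main} follows from a comparison of $\Fill_X(T)$ with the filling volume $\Fill_\infty(T)$ of $T$ in the Banach space $\ell^\infty(X)\supset X$. The general form of this comparison is Theorem~\ref{thm:general}. In the scale invariant cases we obtain the following.

\begin{thm}\label{thm:estimates}
Let $k\geq1$ and let $X$ be a complete metric space which satisfies (b), or (a) with the Euclidean exponents. Then there are $c,C>0$ such that every non-zero cycle $T\in\I_k(X)$, with $V:=\Fill_\infty(T)$ and $D:=\diam(\spt T)$, satisfies
\begin{align}
 \Fill_X(T)&\leq C\,V\log^{k+1}\Big(e+\frac{\M(T)^{k+1}}{V^k}\Big)&&\text{if $V\leq c$},\label{eq:distortion}\\
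 \Fill_X(T)&\leq C\,D\,\M(T)\log^{k}\Big(e+\frac{\M(T)}{D^k}\Big)&&\text{if $D\leq c$}.\label{eq:logcone}
\end{align}
If the hypotheses hold globally, then one can take $c=\infty$.
\end{thm}

\begin{cor}\label{cor:LC}
A complete metric space which is locally (globally) Lipschitz $k$-connected admits local (global) isoperimetric inequalities of Euclidean type for $\I_j(X)$, $j=1,\dots,k$. Moreover, a complete quasiconvex space admits these local inequalities if and only if \eqref{eq:distortion} holds in each of the dimensions $1,\dots,k$.
\end{cor}

For $k\geq 2$ the power of the logarithm in \eqref{eq:logcone} is optimal.

\begin{thm}\label{thm:log}
There is a compact metric space $X$, globally Lipschitz $j$-connected for all $j$, with the following property. For every $k\geq2$ there are $c>0$ and cycles $T_m\in\I_k(X)$ such that $D_m:=\diam(\spt T_m)\to0$, $\M(T_m)/D_m^k\to\infty$ and
\begin{equation*}
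 \Fill_X(T_m)\geq c\,D_m\M(T_m)\log^k\Big(e+\frac{\M(T_m)}{D_m^k}\Big).
\end{equation*}
In particular, $X$ admits global isoperimetric inequalities of Euclidean type in all dimensions, but no local cone type inequality in any dimension $k\geq2$.
\end{thm}

In \cite[Section 1.1]{BWY} it is left open whether, in general, Lipschitz connectedness implies isoperimetric inequalities of Euclidean type, and whether the latter imply cone type inequalities. By Corollary~\ref{cor:LC} and Theorem~\ref{thm:log} the answers are yes and no, respectively. The example also shows that the bound $\Fill_X\leq C\Fill_\infty$ of \cite[Theorem 1.1]{BWY} fails without finite Nagata dimension. For $k\geq2$ the best power of the logarithm in \eqref{eq:distortion} lies between $k$ and $k+1$; we do not determine it.

As in \cite{We2}, flat convergence yields minimizers in homology classes. We write ${\bf H}_k(X)$ for the $k$-th homology group of the complex $\I_*(X)$.

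\begin{thm}\label{thm:homology}
Let $X$ be a compact metric space satisfying (a) or (b). Then every class in ${\bf H}_k(X)$ contains a cycle of least mass, and for every $a<\infty$ only finitely many classes contain a cycle of mass at most $a$.
\end{thm}

\subsection{Outline of the proof of Theorem~\ref{thm:main}}
Both hypotheses allow us to span an integral $j$-current in $X$ on any $j+1$ nearby points, for $j\leq k+1$, compatibly with boundaries. A $(k+1)$-simplex of diameter $r$ receives mass at most $Cr^{k+1-\eta}$ for some $\eta<1$. Given a cycle $T$ with a small filling $S$ in a Banach space, we replace the part of $S$ at distance about $r$ from $\spt T$ by a chain of simplices of diameter about $r$ with vertices in $\spt T$. We span these simplices in $X$ and sum over dyadic $r$. This scheme is due to Young \cite{Yo} and to Basso, Wenger and Young \cite{BWY}, who obtain the chains from covers of bounded multiplicity. Such covers are not available here.

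Instead we proceed in two steps. First, we choose $S$ to be almost minimal for a weighted mass, the weight blowing up at $\spt T$. This bounds the number $N$ of $r$-balls needed to cover the relevant part of $S$, and it forces the mass of this part to decay like a power of $r$. The argument is a weighted form of those in \cite[Theorem 10.6]{AK} and \cite[Lemma 5.3]{We2}. Second, we cut $S$ along a random Voronoi partition with the exponential shifts of Miller, Peng and Xu \cite{MPX}. The coefficients of the chain are intersection numbers with the faces of the partition, much as in White's deformation theorem \cite{Wh}. Each codimension costs only a factor $\log N$, and the decay of the mass absorbs this loss. A loss of the same kind occurs, with real coefficients, in Gromov's comparison of simplicial and systolic volume \cite[Section 6.4]{Gr}.

\medskip

Section~\ref{sec:currents} collects the facts on currents that we use. Simplices are spanned in Section~\ref{sec:simplices}, and the approximating chains are constructed in Section~\ref{sec:approx}. Theorems~\ref{thm:main} and \ref{thm:estimates} and Corollary~\ref{cor:LC} are proved in Section~\ref{sec:flat}. Section~\ref{sec:examples} contains the two examples and Section~\ref{sec:applications} the proof of Theorem~\ref{thm:homology}.

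\section{Currents in metric spaces}\label{sec:currents}
We use the notation of \cite{AK} and \cite{We2} and, as there, assume that all cardinalities are Ulam numbers. Thus $\|T\|$ is the mass measure of $T$ and $T\rstr B$ is its restriction to a Borel set $B$. A current supported in a closed subset is identified with a current in that subset. This does not affect weak convergence, since Lipschitz functions extend. A limit in mass of integral currents is integer rectifiable, and it is integral if its boundary has finite mass.

We write $a\lesssim b$ if $a\leq Cb$ with $C$ depending only on the dimensions of the currents and on the constants and exponents in the hypotheses, but not on $\delta$. We write $a\approx b$ if $a\lesssim b\lesssim a$.

\begin{thm}[{\cite[Section 5]{AK}}]\label{thm:slicing}
Let $Y$ be a complete metric space, $R\in\I_j(Y)$, $1\leq p\leq j$, and let $\pi:Y\to\R^p$ be Lipschitz. For almost every $z\in\R^p$ there is a slice $\langle R,\pi,z\rangle\in\I_{j-p}(Y)$, supported in $\spt R\cap\pi^{-1}(z)$, such that:
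\begin{enumerate}
 \item $\int\psi(z)\langle R,\pi,z\rangle(f,\tau)\,dz=R(f\cdot\psi\circ\pi,\pi,\tau)$ for all $\psi\in C_c(\R^p)$ and all test tuples $(f,\tau)$, and this determines the slices for almost every $z$;
 \item $\int\|\langle R,\pi,z\rangle\|\,dz\leq\prod_{a}\lip(\pi_a)\,\|R\|$;
 \item if $p=1$, then $R\rstr\{\pi\leq z\}$ is integral and
 \begin{equation*}
  \langle R,\pi,z\rangle=\partial(R\rstr\{\pi\leq z\})-(\partial R)\rstr\{\pi\leq z\};
 \end{equation*}
 if $p>1$, the slice is obtained by slicing with $\pi_1,\dots,\pi_p$ in turn.
\end{enumerate}
\end{thm}

By (i), at almost every level slicing is additive and commutes with restriction, and a linear change of $(\pi,z)$ multiplies the slice by the sign of the determinant. By (iii), $\partial\langle R,\pi,z\rangle=(-1)^p\langle\partial R,\pi,z\rangle$ for $p<j$.

\begin{thm}[Wenger]\label{thm:banach}
Let $E$ be a Banach space.
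\begin{enumerate}
 \item Every cycle $R\in\I_j(E)$, $j\geq1$, has a filling of mass at most $C_j\M(R)^{(j+1)/j}$ \cite{We1}.
 \item If a bounded sequence of cycles $R_m\in\I_j(E)$, $j\geq0$, converges weakly to $0$, then $\Fill_E(R_m)\to0$ \cite[Theorems 1.2 and 1.4]{We2}.
\end{enumerate}
\end{thm}

If the cycle in (i) is supported in a closed ball, the filling can be taken in that ball, because the radial retraction is $2$-Lipschitz.

For $R\in\I_j(Y)$ the product $[0,h]\times R$ is an integral current in $\R\times Y$. Its mass measure is at most $(j+1)\mathcal L^1\times\|R\|$ and its boundary is $[h]\times R-[0]\times R-[0,h]\times\partial R$; see \cite[Section 3]{We2} and \cite[Section 3]{BWY}. If $R$ has bounded support in a Banach space, the linear contraction to a point $x$ gives the cone $x*R$. It is supported in the closed convex hull of $\{x\}\cup\spt R$ and satisfies
\begin{equation}\label{eq:cone}
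 \partial(x*R)=R-x*\partial R,\qquad \M(x*R)\lesssim\sup_{y\in\spt R}\|y-x\|\;\M(R).
\end{equation}
For $j=0$ we use the conventions $\partial R:=R(1)\in\Z$ and $x*1:=\cur{x}$.

Finally, for $Q\in\I_1(Y)$ we can write
\begin{equation}\label{eq:matching}
 \partial Q=\sum_{i=1}^{q}(\cur{y_i}-\cur{z_i}),\qquad 2q=\M(\partial Q),\qquad \sum_{i=1}^q d(y_i,z_i)\leq\M(Q).
\end{equation}
Indeed, by Kantorovich duality the cost of an optimal matching is the supremum of $\partial Q(f)$ over bounded $1$-Lipschitz functions $f$.

\section{Spaces admitting fillings of small simplices}\label{sec:simplices}
A $j$-simplex in $X$ is a tuple $\sigma=(x_0,\dots,x_j)\in X^{j+1}$, and $\diam\sigma$ is the diameter of its set of vertices. A simplicial chain is a finite integer combination $P=\sum a_\sigma\sigma$, with the usual boundary. We set $|P|:=\sum|a_\sigma|$ and call the largest diameter of a simplex occurring in $P$ the mesh of $P$. Let $x*(x_0,\dots,x_j):=(x,x_0,\dots,x_j)$. The first identity in \eqref{eq:cone} then holds for simplicial chains too, if the boundary of a $0$-chain is the sum of its coefficients and $x*1:=(x)$.

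\begin{defn}
Let $0<\theta\leq1$. A complete metric space $X$ admits $\theta$-fillings up to dimension $k+1$ if there are $C,\delta>0$ and a chain map $\Lambda$, from the simplicial chains of dimension at most $k+1$ and mesh at most $\delta$ to $\I_*(X)$, such that $\Lambda(x)=\cur{x}$ for $x\in X$ and
\begin{equation*}
 \M(\Lambda\sigma)\leq C(\diam\sigma)^{\theta j}\qquad\text{for all $j$-simplices $\sigma$ in its domain, $j\geq1$.}
\end{equation*}
\end{defn}

We assume $\delta\leq1$ if $\theta<1$, and we allow $\delta=\infty$ if $\theta=1$.

\begin{prop}\label{prop:fillings}
Let $X$ be a complete metric space.
\begin{enumerate}
 \item If $X$ is quasiconvex and admits local isoperimetric inequalities with exponents $\alpha_j\in(0,\frac{j+1}{j}]$, $j=1,\dots,k$, then it admits $\theta$-fillings up to dimension $k+1$ with $\theta=\alpha_1\cdots\alpha_k/(k+1)$.
 \item If $X$ is locally Lipschitz $k$-connected, then it admits $1$-fillings up to dimension $k+1$.
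\end{enumerate}
If $\theta=1$ and the hypotheses hold globally, one can take $\delta=\infty$.
\end{prop}

\begin{proof}
(i) Put $\beta_1:=1$ and $\beta_{j+1}:=\alpha_j\beta_j$. We define $\Lambda$ on $j$-simplices by induction, with $\M(\Lambda\sigma)\lesssim(\diam\sigma)^{\beta_j}$. For $j=1$ we use a short curve. If $\sigma$ is a $(j+1)$-simplex of small diameter, then $\Lambda\partial\sigma$ is a cycle of mass $\lesssim(\diam\sigma)^{\beta_j}$, and we let $\Lambda\sigma$ be a filling provided by the isoperimetric inequality. Since $\beta_j/j$ is non-increasing, $\beta_j\geq\theta j$ for $j\leq k+1$.

(ii) We construct maps $f_\sigma:\Delta^j\to X$ on the standard simplex with $\lip(f_\sigma)\lesssim\diam\sigma$, starting with the vertices. The maps belonging to the facets of $\sigma$ fit together to a map on $\partial\Delta^j$ with Lipschitz constant $\lesssim\diam\sigma$, and we let $f_\sigma$ be an extension of it. Set $\Lambda\sigma:=f_{\sigma\#}\cur{\Delta^j}$.
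\end{proof}

From now on $E:=\R\times\ell^\infty(X)$ carries the maximum norm, and $X$ is identified with its isometric copy in $\{0\}\times\ell^\infty(X)$. For a simplex $\sigma=(x_0,\dots,x_p)$ and a current or simplicial chain $Q$ we write $\sigma*Q:=x_0*(x_1*\cdots*(x_p*Q))$. If $\sigma^a$ denotes $\sigma$ with $x_a$ deleted, then \eqref{eq:cone} gives
\begin{equation}\label{eq:join}
 \partial(\sigma*Q)=\sum_{a=0}^p(-1)^a\sigma^a*Q+(-1)^{p+1}\sigma*\partial Q.
\end{equation}
The current $\cur{\sigma}:=\sigma*1$ is the affine simplex in $E$, and $P\mapsto\cur{P}$ is a chain map.

\begin{lem}\label{lem:compare}
If $X$ admits $\theta$-fillings up to dimension $k+1$, then every simplicial $k$-cycle $P$ of mesh at most $r\leq\delta$ satisfies $\Fill_E(\Lambda P-\cur{P})\lesssim r^{\theta(k+1)}|P|$.
\end{lem}

\begin{proof}
For $j$-simplices $\sigma$ with $j\leq k$ we define $H\sigma\in\I_{j+1}(E)$ such that $\partial H\sigma=\Lambda\sigma-\cur{\sigma}-H\partial\sigma$ and $\M(H\sigma)\lesssim(\diam\sigma)^{\theta(j+1)}$. On vertices let $H:=0$. For $j\geq1$ the prescribed boundary is, by induction, a cycle of mass $\lesssim(\diam\sigma)^{\theta j}$, so Theorem~\ref{thm:banach}(i) provides $H\sigma$. Then $HP$ is the required filling.
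\end{proof}

\section{Approximation by simplicial chains}\label{sec:approx}
In this section $X$ is an arbitrary complete metric space and $T\in\I_k(X)$, $k\geq1$, is a non-zero cycle. We fix $h>0$ and a continuous non-increasing function $w:(0,\infty)\to[1,\infty)$ with $w(t)\leq4w(2t)$ and $w(0):=\lim_{t\to0}w(t)=\infty$. We assume that
\begin{equation*}
 A:=\M(T)\int_0^hw(t)\,dt+w(h)\Fill_\infty(T)
\end{equation*}
is finite, and we set $t_n:=2^{-n}h$ for $n\in\Z$.

\subsection{Fillings with controlled covering numbers}

\begin{lem}\label{lem:layers}
There are closed sets $K_n\subset E$, numbers $m_n\geq0$, cycles $T_n\in\I_k(E)$ and currents $S_n\in\I_{k+1}(E)$, $n\in\Z$, with the following properties:
\begin{enumerate}
 \item $\partial S_n=T_n-T_{n-1}$, and $T_n\to T$ weakly as $n\to\infty$;
 \item $S_n$, $T_n$ and $T_{n-1}$ are supported in $K_n$;
 \item $\M(S_n)$, $t_n\M(T_n)$ and $t_n\M(T_{n-1})$ are at most $m_n$, and $\sum_nw(t_n)m_n\lesssim A$;
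 \item $K_n$ is covered by $N_n\lesssim A/t_n^{k+1}$ balls of radius $6t_n$ centered in $\spt T$. In particular, $K_n\neq\emptyset$ implies $t_n^{k+1}\lesssim A$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\varrho:=\dist(\cdot,\spt T)$ and $\M_w(S):=\int w\circ\varrho\,d\|S\|$. Let $\mathcal M$ be the set of $S\in\I_{k+1}(E)$ with $\partial S=T$ and $\M_w(S)<\infty$, with the metric $\M_w(S-S')$. This space is complete, because $\M\leq\M_w$ and $\M_w$ is lower semicontinuous under convergence in mass. If $Q$ is a filling of $T$ in $\ell^\infty(X)$ of mass at most $2\Fill_\infty(T)$, then $[h]\times Q-[0,h]\times T$ has boundary $T$ and weighted mass $\lesssim A$, since $\varrho(t,y)\geq t$. Ekeland's principle \cite{Ek} therefore gives $S\in\mathcal M$ with $\M_w(S)\lesssim A$ and
\begin{equation}\label{eq:ekeland}
 \M_w(S)\leq\M_w(S')+\tfrac12\M_w(S-S')\qquad\text{for all $S'\in\mathcal M$.}
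\end{equation}

Let $x\in\spt S$ with $\varrho(x)>0$ and put $\beta(s):=\|S\|(B(x,s))$. For almost every $s<\varrho(x)/2$, Theorems~\ref{thm:slicing} and \ref{thm:banach} give a filling $Q_s$ of $\partial(S\rstr B(x,s))$ in $B(x,s)$ with $\M(Q_s)\lesssim\beta'(s)^{(k+1)/k}$. Taking $S'=S-S\rstr B(x,s)+Q_s$ in \eqref{eq:ekeland} we get $\M_w(S\rstr B(x,s))\leq3\M_w(Q_s)$. On $B(x,s)$ the function $w\circ\varrho$ varies by a factor of at most $16$, so $\beta(s)\lesssim\beta'(s)^{(k+1)/k}$. As $\beta$ is positive and non-decreasing, integration yields
\begin{equation}\label{eq:density}
 \|S\|(B(x,s))\gtrsim s^{k+1}\qquad\text{for $0<s<\varrho(x)/2$.}
\end{equation}

Set $K_n:=\spt S\cap\{t_n\leq\varrho\leq4t_n\}$ and $m_n:=\|S\|(K_n)$. Choose $s_n\in(t_n,2t_n)$ such that $T_n:=\partial(S\rstr\{\varrho>s_n\})=-\langle S,\varrho,s_n\rangle$ is integral and $t_n\M(T_n)\leq\|S\|(\{t_n<\varrho<2t_n\})$. Put $S_n:=S\rstr\{s_n<\varrho\leq s_{n-1}\}$. Since $w(0)=\infty$, the set $\spt T$ is $\|S\|$-negligible, so $S\rstr\{\varrho>s_n\}\to S$ in mass. This gives (i), and (ii) is clear. Each point lies in at most three of the $K_n$, and $w(t_n)\leq16\,w\circ\varrho$ on $K_n$, whence (iii). By \eqref{eq:density} a $t_n$-separated subset of $K_n$ has $\lesssim A/t_n^{k+1}$ elements. Take a maximal one and move each of its points by at most $5t_n$ into $\spt T$ to obtain (iv).
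\end{proof}

\subsection{Slicing along a random partition}\label{subsec:random}
Let $x_1,\dots,x_N\in X$ and $\lambda>0$. Let $g_1,\dots,g_N$ be independent random variables with density $\varphi(t)=e^{-t}\chi_{(0,\infty)}(t)$ and distribution function $F$. Note that $\varphi\leq1-F$. On $E$ define
\begin{equation*}
 d_i(y):=\lambda\|y-x_i\|,\qquad u_i:=g_i-d_i,\qquad U_i:=\{u_i=\max\nolimits_lu_l\}.
\end{equation*}
For $R\in\I_j(E)$ and a tuple $I=(i_0,\dots,i_p)$ of distinct indices, $p\leq j$, set
\begin{equation*}
 R_I:=\langle R,\pi_I,z_I\rangle\rstr U_{i_0},\qquad\pi_I:=(d_{i_0}-d_{i_a})_{a=1}^p,\qquad z_I:=(g_{i_0}-g_{i_a})_{a=1}^p.
\end{equation*}
For $p=0$ this means $R_i=R\rstr U_i$. Let $\mathcal J_p$ be the set of increasing tuples of length $p+1$, let $x_I:=(x_{i_0},\dots,x_{i_p})$, and define the simplicial $j$-chain
\begin{equation*}
 \Phi(R):=\sum_{I\in\mathcal J_j}R_I(1)\,x_I.
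\end{equation*}
Almost surely, $R_I$ and $\Phi(R)$ are additive in $R$ on any given countable group of currents.

\begin{lem}\label{lem:random}
For every $R\in\I_j(E)$ the following hold almost surely:
\begin{enumerate}
 \item $R_I$ is integral, alternating in $I$ and supported in $\spt R\cap\bigcap_{i\in I}U_i$, and $\sum_iR_i=R$;
 \item $\partial R_I=(-1)^p(\partial R)_I+\sum_{l\notin I}R_{(I,l)}$ if $p<j$;
 \item $\partial\Phi(R)=\Phi(\partial R)$ if $j\geq1$, and $\partial\Phi(R)=R(1)$ if $j=0$.
\end{enumerate}
Moreover, for $0\leq p\leq j$,
\begin{equation}\label{eq:expectation}
 \mathbb E\sum_{I\in\mathcal J_p}\M(R_I)\leq(2\lambda)^p\M(R).
\end{equation}
\end{lem}

\begin{proof}
The differences $g_{i_0}-g_l$, $l\neq i_0$, have an absolutely continuous joint distribution. Hence statements that hold for almost all slicing levels hold almost surely. On the set $\{\pi_I=z_I\}$ the functions $u_i$, $i\in I$, coincide, and so do the sets $U_i$, $i\in I$. A permutation of $I$ changes $(\pi_I,z_I)$ by a linear map whose determinant is the sign of the permutation. Thus $R_I$ is alternating and has the stated support. Almost surely $\|R\|(U_i\cap U_l)=0$ for $i\neq l$, so $\sum R_i=R$.

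The current $R_I$ is obtained by restricting $\langle R,\pi_I,z_I\rangle$ successively to the sets $\{d_{i_0}-d_l\leq g_{i_0}-g_l\}$, $l\notin I$. By Theorem~\ref{thm:slicing}(iii) each restriction preserves integrality and adds one slice to the boundary. As slicing commutes with the other restrictions, the term contributed by $l$ is $R_{(I,l)}$. This proves (i) and (ii).

If $j\geq1$, the coefficient of $x_I$, $I\in\mathcal J_{j-1}$, in $\partial\Phi(R)$ is
\begin{equation*}
 \sum_{l\notin I}R_{(l,I)}(1)=(-1)^j\sum_{l\notin I}R_{(I,l)}(1)=(\partial R)_I(1),
\end{equation*}
by (ii) and since $(\partial R_I)(1)=0$. For $j=0$, (iii) follows from $\sum R_i=R$.

It remains to prove \eqref{eq:expectation} for $p\geq1$. We compute $\mathbb E\,\M(R_I)$ by integrating first over the $g_l$ with $l\notin I$, then over $z_I$, and last over $g_{i_0}$. A point $y$ of the slice satisfies $\pi_I(y)=z_I$. With $t:=g_{i_0}-d_{i_0}(y)$ this means $g_i=t+d_i(y)$ for $i\in I$, and then $y$ lies in $U_{i_0}$ with probability $\prod_{l\notin I}F(t+d_l(y))$. The components of $\pi_I$ are $2\lambda$-Lipschitz. Theorem~\ref{thm:slicing}(ii) and Fubini's theorem thus give $\mathbb E\,\M(R_I)\leq(2\lambda)^p\int q_I\,d\|R\|$, where
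\begin{equation*}
 q_I(y):=\int_\R\prod_{i\in I}\varphi(t+d_i(y))\prod_{l\notin I}F(t+d_l(y))\,dt.
\end{equation*}
Use $\varphi\leq1-F$ in the factors belonging to $i_1,\dots,i_p$. This shows that $q_I(y)$ is at most the probability that
\begin{equation*}
 u_{i_a}(y)>u_{i_0}(y)>u_l(y)\qquad\text{for all $a\geq1$ and all $l\notin I$.}
\end{equation*}
For distinct $I\in\mathcal J_p$ these events are disjoint. Hence $\sum_Iq_I\leq1$.
\end{proof}

\begin{lem}\label{lem:homotopy}
Let $R\in\I_k(E)$ be a cycle with bounded support, and fix $g$ such that (i) and (ii) of Lemma~\ref{lem:random} hold. Then
\begin{equation}\label{eq:hom1}
 \partial\sum_{p=0}^k(-1)^p\sum_{I\in\mathcal J_p}x_I*R_I=R-\cur{\Phi(R)}.
\end{equation}
If $\Phi'$ belongs to a second random partition, with its own points and its own parameter $\lambda'$, then almost surely
\begin{equation}\label{eq:hom2}
 \partial\sum_{p=0}^k(-1)^p\sum_{I\in\mathcal J_p}x_I*\Phi'(R_I)=\Phi'(R)-\Phi(R).
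\end{equation}
\end{lem}

\begin{proof}
Let $\Psi$ be the identity in the first case and $\Phi'$ in the second. Set
\begin{equation*}
 H_p:=\sum_{I\in\mathcal J_p}x_I*\Psi(R_I),\qquad G_p:=\sum_{I\in\mathcal J_p}x_I*\partial\Psi(R_I),\qquad G_{-1}:=\Psi(R).
\end{equation*}
If $J$ arises from $I\in\mathcal J_p$ by deleting $l=i_a$, then $(-1)^aR_I=(-1)^pR_{(J,l)}$. Hence \eqref{eq:join} and Lemma~\ref{lem:random} give $\partial H_p=(-1)^p(G_{p-1}-G_p)$. The left-hand sides therefore equal $\Psi(R)-G_k$. For $I\in\mathcal J_k$ we have $\partial\Psi(R_I)=R_I(1)$, so $G_k$ equals $\cur{\Phi(R)}$ in the first case and $\Phi(R)$ in the second.
\end{proof}

\subsection{Approximation at all scales}
Fix $\kappa\geq1$. With the notation of Lemma~\ref{lem:layers} let
\begin{equation*}
 r_n:=6\kappa t_n,\qquad L_n:=\log\big(e+A/t_n^{k+1}\big),\qquad\varepsilon_n:=(L_n+\kappa)L_n^k\,m_n.
\end{equation*}

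\begin{prop}\label{prop:approx}
There are simplicial $k$-cycles $P_n$ and simplicial $(k+1)$-chains $W_n$, $n\in\Z$, with vertices in $\spt T$ and of mesh at most $8r_n$, such that $\partial W_n=P_n-P_{n-1}$ and
\begin{equation*}
 r_n^{k+1}\big(|P_n|+|W_n|\big)+\Fill_E(T_n-\cur{P_n})\lesssim\varepsilon_n.
\end{equation*}
\end{prop}

\begin{proof}
We proceed by induction on $n$. If $K_n=\emptyset$, which holds for all sufficiently negative $n$, then $T_{n-1}=T_n=0$ and we set $P_n:=0$ and $W_n:=0$.

Otherwise we apply Section~\ref{subsec:random} to the $N_n$ centers from Lemma~\ref{lem:layers}(iv), with $\lambda_n:=\log(4N_n)/r_n\lesssim L_n/r_n$, and call the resulting map $\Phi_n$. The pieces $(T_n)_I$ are taken with respect to this partition. The pieces $(T_{n-1})_I$ and the corresponding simplices $x_I$ are those already fixed in step $n-1$; there are none if $K_{n-1}=\emptyset$. We choose $g$ such that Lemmas~\ref{lem:random} and \ref{lem:homotopy} apply to the finitely many currents involved, such that $\max_ig_i\leq\log(4N_n)$, and such that
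\begin{align}
 \sum_{p=0}^k\lambda_n^{-p}\sum_{I\in\mathcal J_p}\M((T_n)_I)&\lesssim\M(T_n),\label{eq:choice1}\\
 |\Phi_n(S_n)|&\lesssim(L_n/r_n)^{k+1}\M(S_n),\label{eq:choice2}\\
 \sum_{p=0}^k\sum_{I\in\mathcal J_p}|\Phi_n((T_{n-1})_I)|&\lesssim(L_n/r_n)^{k}\M(T_{n-1}).\label{eq:choice3}
\end{align}
This is possible. Indeed, the bound on $\max g_i$ fails with probability at most $\frac14$. The three inequalities hold in expectation by \eqref{eq:expectation}; for \eqref{eq:choice3} we also use \eqref{eq:choice1} from step $n-1$ and $\lambda_{n-1}\lesssim L_n/r_n$. After multiplying the constants by $8$, each of them fails with probability at most $\frac18$. The constants do not accumulate, as \eqref{eq:choice1} does not depend on earlier steps.

Define $P_n:=\Phi_n(T_n)$ and
\begin{equation*}
 W_n:=\Phi_n(S_n)+\sum_{p=0}^k(-1)^p\sum_{I\in\mathcal J_p}x_I*\Phi_n((T_{n-1})_I).
\end{equation*}
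Then $\partial W_n=P_n-P_{n-1}$ by Lemma~\ref{lem:random}(iii) and \eqref{eq:hom2}. On $K_n$ we have $\max_lu_l\geq-\lambda_nr_n$, while $g_i\leq\lambda_nr_n$. Hence $K_n\cap U_i\subset B(x_i,2r_n)$. By Lemma~\ref{lem:random}(i), the vertices of each simplex of $P_n$ or $W_n$ therefore lie within $2r_{n-1}=4r_n$ of a common point. This bounds the mesh. The bounds on $|P_n|$ and $|W_n|$ follow from \eqref{eq:choice1}--\eqref{eq:choice3} and Lemma~\ref{lem:layers}(iii). Finally, \eqref{eq:hom1}, \eqref{eq:cone} and \eqref{eq:choice1} give
\begin{equation*}
 \Fill_E(T_n-\cur{P_n})\lesssim\sum_{p=0}^kr_n^{p+1}\lambda_n^p\,\M(T_n)\lesssim\kappa L_n^km_n.\qedhere
\end{equation*}
\end{proof}

\section{Flat convergence for $k$-dimensional integral currents}\label{sec:flat}
By Proposition~\ref{prop:fillings}, Theorem~\ref{thm:main} and inequality \eqref{eq:distortion} are special cases of the following result.

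\begin{thm}\label{thm:general}
Let $k\geq1$ and let $X$ be a complete metric space admitting $\theta$-fillings up to dimension $k+1$ for some $\theta>\frac{k}{k+1}$. Set $\eta:=(k+1)(1-\theta)\in[0,1)$. There is $c>0$ such that every non-zero cycle $T\in\I_k(X)$ with $V:=\Fill_\infty(T)\leq c\,\delta^{k+1}$ satisfies
\begin{equation}\label{eq:general}
 \Fill_X(T)\lesssim\M(T)^\eta\,V^{1-\eta}\log^{k+1}\Big(e+\frac{\M(T)^{k+1}}{V^k}\Big).
\end{equation}
Moreover, the conclusion of Theorem~\ref{thm:main} holds in $X$.
\end{thm}

By Theorem~\ref{thm:sharp} and Proposition~\ref{prop:fillings}, the last assertion fails for $\theta\leq\frac{k}{k+1}$, so the range of $\theta$ is exact for every $k$. The same threshold appears in Z\"ust's integration of H\"older forms \cite{Zu}.

\subsection{Summing over the scales}

\begin{lem}\label{lem:sum}
Let $X$ be as in Theorem~\ref{thm:general}. In the situation of Proposition~\ref{prop:approx}, if $8r_{n_0}\leq\delta$, then
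\begin{equation*}
 \Fill_X(T-\Lambda P_{n_0})\lesssim\sum_{n>n_0}r_n^{-\eta}\varepsilon_n.
\end{equation*}
\end{lem}

\begin{proof}
We may assume that the sum is finite. Since $\M(\Lambda W_n)\lesssim r_n^{k+1-\eta}|W_n|\lesssim r_n^{-\eta}\varepsilon_n$, the series $\sum_{n>n_0}\Lambda W_n$ converges in mass to an integer rectifiable current $W$ in $X$ whose mass obeys the desired bound. The partial sums have boundaries $\Lambda P_n-\Lambda P_{n_0}$. For large $n$, Lemma~\ref{lem:compare} and Proposition~\ref{prop:approx} give
\begin{equation*}
 \Fill_E(\Lambda P_n-T_n)\lesssim r_n^{-\eta}\varepsilon_n\longrightarrow0.
\end{equation*}
As $T_n\to T$ weakly, also $\Lambda P_n\to T$ weakly. Thus $\partial W=T-\Lambda P_{n_0}$, and $W$ is integral.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}
Choose $\gamma:=(1+\eta)/2\in(\eta,1)$ and apply Section~\ref{sec:approx} with
\begin{equation*}
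 h:=V/\M(T),\qquad w(t):=\max\{1,(h/t)^\gamma\},\qquad\kappa:=1.
\end{equation*}
Then $A\approx V$. With $L:=\log(e+\M(T)^{k+1}/V^k)$ we have $L_n\lesssim L+\max\{n,0\}$. By Lemma~\ref{lem:layers}(iv) there is $n_0$ with $K_{n_0}=\emptyset$ and $r_{n_0}^{k+1}\lesssim V$. Then $P_{n_0}=0$, and $8r_{n_0}\leq\delta$ if $c$ is small. Lemmas~\ref{lem:sum} and \ref{lem:layers}(iii) yield
\begin{equation*}
 \Fill_X(T)\lesssim\sum_nt_n^{-\eta}L_n^{k+1}m_n\lesssim V\sup_n\frac{t_n^{-\eta}L_n^{k+1}}{w(t_n)}\lesssim Vh^{-\eta}L^{k+1},
\end{equation*}
because $0\leq\eta<\gamma$. This is \eqref{eq:general}.

Next let $j\in\{k-1,k\}$ and let $(Z_m)\subset\I_j(X)$ be a bounded sequence of cycles converging weakly to $0$. We claim that $\Fill_X(Z_m)\to0$. By Theorem~\ref{thm:banach}(ii) we have $\Fill_\infty(Z_m)\to0$. If $j\geq1$, the claim follows from \eqref{eq:general} in dimension $j$, which applies since $\theta>\frac{j}{j+1}$. If $j=0$, then by \eqref{eq:matching} $Z_m$ is a sum of boundedly many terms $\cur{y}-\cur{z}$ with $d(y,z)\to0$, and we fill each of them with $\Lambda(z,y)$.

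Now suppose that a bounded sequence $(T_m)\subset\I_k(X)$ converges weakly to $T$. The claim gives $R_m\in\I_k(X)$ with $\partial R_m=\partial(T-T_m)$ and $\M(R_m)\to0$; if the $T_m$ are cycles we take $R_m=0$. Applying the claim once more we get $\Fill_X(T-T_m-R_m)\to0$, and so $\mathcal F(T-T_m)\to0$. Conversely, $\mathcal F\leq\Fill_X$, and flat convergence implies weak convergence in any space. \qed

\subsection{Proof of Theorem~\ref{thm:estimates} and Corollary~\ref{cor:LC}}
Here $\theta=1$ and $\eta=0$, and of the theorem only \eqref{eq:logcone} remains. To save one logarithm we use partitions that are much coarser than the layers of Lemma~\ref{lem:layers}. Suppose $D$ is finite and $48D\leq\delta$. Let $L:=\log(e+\M(T)/D^k)$ and $s:=D/L$, and take
\begin{equation*}
 h:=D,\qquad w(t):=\max\big\{1,\,L\min\{(s/t)^{1/2},(s/t)^2\}\big\},\qquad\kappa:=L.
\end{equation*}
We have $\int_0^Dw\leq4D$ and $w(D)=1$, and $\Fill_\infty(T)\lesssim D\M(T)$ by \eqref{eq:cone}. Hence $A\lesssim D\M(T)$. Choose $n_0$ with $s/2<t_{n_0}\leq s$, so that $3D<r_{n_0}\leq6D$. For $n=n_0+i$, $i\geq0$, we obtain
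\begin{equation*}
 L_n\lesssim L+i,\qquad m_n\lesssim\frac{A}{w(t_n)}\lesssim\frac{2^{-i/2}D\M(T)}{L}.
\end{equation*}
Therefore $\sum_{n\geq n_0}\varepsilon_n\lesssim D\M(T)L^k$. For $x\in\spt T$ the current $\Lambda(x*P_{n_0})$ fills $\Lambda P_{n_0}$ and has mass $\lesssim D^{k+1}|P_{n_0}|\lesssim\varepsilon_{n_0}$. Together with Lemma~\ref{lem:sum} this proves \eqref{eq:logcone}.

By Theorem~\ref{thm:banach}(i) the ratio $v:=V/\M(T)^{(k+1)/k}$ is bounded above, and hence so is $v\log^{k+1}(e+v^{-k})$. Thus \eqref{eq:distortion} implies the local isoperimetric inequality of Euclidean type for $\I_k(X)$, and the global one if $c=\infty$. Applying this and Theorem~\ref{thm:estimates} in the dimensions $1,\dots,k$ gives Corollary~\ref{cor:LC}. \qed

\section{Optimality of the results}\label{sec:examples}

\subsection{Proof of Theorem~\ref{thm:sharp}}
We first reduce isoperimetric inequalities in a polyhedron to cellular cycles. The cells are allowed to have very different sizes.

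\begin{lem}\label{lem:cellular}
Let $Y$ be a finite complex of convex polytopes in a Euclidean space, connected and endowed with its length metric. Every cycle $Z\in\I_j(Y)$, $j\geq1$, can be written as $P+\partial S$ with $P$ cellular, $\M(P)\lesssim\M(Z)$ and $\M(S)\lesssim\M(Z)^{(j+1)/j}$. The constants depend only on the set of similarity classes of the cells.
\end{lem}

\begin{proof}
Suppose $Z$ is supported in the $d$-skeleton, $d>j$, and has mass $m>0$ in the interior of a $d$-cell $\tau$. We find $S_\tau\in\I_{j+1}(\tau)$ with $\M(\partial S_\tau)\lesssim m$ and $\M(S_\tau)\lesssim m^{(j+1)/j}$ such that $Z+\partial S_\tau$ has no mass in this interior. Doing so for all $d$-cells and for decreasing $d$ we arrive at a cycle in the $j$-skeleton, which is cellular by the constancy theorem \cite[4.1.31]{Fe}.

By scaling we may assume $\diam\tau=1$. Take the barycenter of $\tau$ as origin and let $\rho$ be the Minkowski functional of $\tau$, extended by $1$ outside $\tau$. Let $s:=\min\{m^{1/j},\frac12\}$. Define $f(x):=x/\max\{\rho(x),1-s\}$ on $\tau$, and let $f$ be the identity on the rest of the $d$-skeleton. The linear homotopy gives $f_\#Z-Z=\partial S'$ with $S'\in\I_{j+1}(\tau)$, $\M(S')\lesssim sm$ and $\M(\partial S')\lesssim m$. For a suitable $t\in(1-s,1)$ the current $Q:=f_\#(Z\rstr\{\rho\leq t\})$ is integral, with $\M(Q)\lesssim m$ and $\mu:=\M(\partial Q)\lesssim m/s$. It agrees with $f_\#Z$ in the interior of $\tau$, and $\partial Q$ is supported in $\partial\tau$.

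The cycle $\partial Q$ has a filling $Q'$ in $\partial\tau$ with $\M(Q')\lesssim m$. For $j=1$ this follows from \eqref{eq:matching}. For $j\geq2$, the deformation theorem \cite[4.2.9]{Fe} gives a filling in the Lipschitz $(d-1)$-sphere $\partial\tau$ of mass $\lesssim\min\{\mu,\mu^{j/(j-1)}\}\lesssim m$. Now fill $Q-Q'$ by $S''$ in $\tau$ with $\M(S'')\lesssim m^{(j+1)/j}$, and put $S_\tau:=S'-S''$.
\end{proof}

Increasing an exponent strengthens a local isoperimetric inequality. We may therefore assume $\alpha_1\cdots\alpha_k=k$, and then $\alpha_j\geq1$ for all $j$.

\medskip
\noindent\emph{The building blocks.}
Let $\Sigma$ be a closed oriented triangulated $k$-manifold with $N$ simplices of dimension $k$, where $N$ ranges over a sequence tending to infinity. For $k=1$ we take circles. For $k\geq2$ we require that, uniformly in $N$,
\begin{equation}\label{eq:expander}
 |f|\lesssim|\partial f|\qquad\text{for every integer $k$-chain $f$ of $\Sigma$ with $|f|\leq N/2$.}
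\end{equation}
This holds if the dual graphs form a family of expanders. It thus suffices to fix a triangulation of $(S^1\times S^{k-1})\#(S^1\times S^{k-1})$, whose fundamental group maps onto the free group of rank two, and to take the covers given by an expanding family of Schreier graphs of that free group; see \cite{Lu}.

Put $r:=N^{-1/k}$ and $\ell_i:=2^ir$. Let $n_j:=0$ for $0\leq j\leq k-2$, and let $n_{k-1}\leq n_k$ be the largest integers with $\ell_{n_{k-1}}\leq r^{1/\alpha_k}$ and $\ell_{n_k}\leq r^{k/(k+1)}$. Then $n_0=0$, also for $k=1$, and the assumptions on the exponents give
\begin{equation}\label{eq:scales}
 \ell_{n_j}^{\,j+1}\approx\ell_{n_{j-1}}^{\,j\alpha_j}\quad(1\leq j\leq k),\qquad N\ell_{n_k}^{\,k+1}\approx1.
\end{equation}
Let $o*\Sigma$ be the simplicial cone over $\Sigma$, let $\Sigma^{(j)}$ be the $j$-skeleton, and define
\begin{equation*}
 Y:=\bigcup_{j=0}^k\big(\Sigma\cup(o*\Sigma^{(j)})\big)\times[n_j,n_k].
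\end{equation*}
The cells of $Y$ are the horizontal cells $\tau\times\{i\}$ and the vertical cells $\tau\times[i,i+1]$, with $\tau$ a simplex and $i$ an integer. We realize $o*\Sigma$ as a subcomplex of a standard simplex, and these cells as $\ell_i\tau$ and $\bigcup_{\ell_i\leq t\leq\ell_{i+1}}t\tau$. The similarity classes of cells do not depend on $N$, and a $j$-cell at level $i$ has mass $\approx\ell_i^j$. In its length metric $Y$ has diameter $\lesssim\ell_{n_k}$, which tends to $0$ as $N\to\infty$.

The cycle $T:=\cur{\Sigma\times\{0\}}$ has mass $\approx Nr^k=1$. Since $\dim Y=k+1$, every filling of $T$ is cellular, by the constancy theorem. Let $\tau$ be a $k$-simplex of $\Sigma$. Comparing coefficients on $\tau\times\{i\}$ for $i=0,\dots,n_k$ in turn, we see that a filling contains all the cells $\tau\times[i,i+1]$, and finally $(o*\tau)\times\{n_k\}$, with coefficient $\pm1$. By \eqref{eq:scales},
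\begin{equation}\label{eq:lower}
 \Fill_Y(T)\gtrsim1.
\end{equation}

\medskip
\noindent\emph{The isoperimetric inequalities.}
We show that $\Fill_Y(P)\lesssim\M(P)^{\alpha_j}$ for $j$-cycles $P$ of small mass, uniformly in $N$. By Lemma~\ref{lem:cellular} we may assume that $P$ is cellular.

Suppose first that $P$ lies at levels $\geq n_{j-1}$. This is automatic unless $j=k\geq2$. Push the part of $P$ below level $n_j$ vertically up to that level. Then contract the resulting cycle into the segment $o\times[0,n_k]$ by the chain homotopy $\tau\times J\mapsto(o*\tau)\times J$, which is taken to be zero if $o\in\tau$. Both steps take place in $Y$, and a segment carries no non-zero $j$-cycle. A cell of $P$ at level $i$ contributes $\lesssim\ell_i^{j+1}+\ell_{n_j}^{j+1}$ to the mass of the filling so obtained. Since $|P|$ is an integer and $\alpha_j\geq1$, \eqref{eq:scales} gives
\begin{equation*}
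 \Fill_Y(P)\lesssim\M(P)^{\frac{j+1}{j}}+|P|\,\ell_{n_j}^{\,j+1}\lesssim\M(P)^{\frac{j+1}{j}}+\big(|P|\,\ell_{n_{j-1}}^{\,j}\big)^{\alpha_j}\lesssim\M(P)^{\alpha_j}.
\end{equation*}

Now let $j=k\geq2$ and $n:=n_{k-1}\geq1$. For $i<n$ let $p_i\times\{i\}$ and $q_i\times[i,i+1]$ be the horizontal and vertical parts of $P$. Below level $n$ all horizontal $k$-cells come from $\Sigma$, so $f_i:=p_0+\dots+p_i$ is a $k$-chain of $\Sigma$. From $\partial P=0$ we get $q_i=\pm\partial f_i$. Moreover $|f_i|\leq|P|\lesssim N\M(P)$, so \eqref{eq:expander} yields $|f_i|\lesssim|q_i|$ if $\M(P)$ is small. Pushing $P$ up to level $n$ sweeps out the chain $\pm\sum_{i<n}f_i\times[i,i+1]$, whose mass is
\begin{equation*}
 \lesssim\sum_{i<n}|q_i|\,\ell_i^{k+1}\lesssim\M(P)^{\frac{k+1}{k}}.
\end{equation*}
The new cycle is the sum of $f_{n-1}\times\{n\}$ and the part of $P$ at levels $\geq n$. Its mass is $\lesssim|q_{n-1}|\ell_n^k+\M(P)\lesssim\M(P)$, and the first case applies to it.

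\medskip
\noindent\emph{The space.}
Take a sequence of blocks $Y_m$ with $N\to\infty$, with their cycles $T_m$, and let $X$ be their wedge at the points $o\times\{0\}$. Then $X$ is compact and geodesic, and each $Y_m$ is a $1$-Lipschitz retract of $X$. A cycle of positive dimension in $X$ is the sum of its images under these retractions, and their masses add up to its mass. Since $\alpha_j\geq1$, the isoperimetric inequalities pass to $X$.

The $T_m$ have bounded mass and their supports shrink to the wedge point $x_0$. As they are cycles, $T_m(f,\pi)=T_m(f-f(x_0),\pi)\to0$ for every test tuple $(f,\pi)$. Suppose that $T_m=R_m+\partial S_m$ with $\M(R_m)+\M(S_m)\to0$ along a subsequence. The isoperimetric inequality, applied to the cycles $R_m$, then gives $\Fill_X(T_m)\to0$, contradicting \eqref{eq:lower}. \qed

\subsection{Proof of Theorem~\ref{thm:log}}
Let $k\geq2$. There are closed oriented hyperbolic $k$-manifolds $\Sigma$ of arbitrarily large volume whose injectivity radius $10\ell$ satisfies $\ell\gtrsim\log\vol(\Sigma)$ and $\ell\geq1$, namely congruence covers of a compact arithmetic manifold; see \cite{Mu}. Choose a smooth triangulation of $\Sigma$ with simplices of diameter less than $\ell$ and with vertices $p_1,\dots,p_N$. Write $|\nu|$ for the $\ell^1$-norm on $\R^N$, and give $\R^N\times\R^N$ the norm $\|y\|_\infty+|\nu|$. Let $X_\Sigma$ be the compact set of all $(y,\nu)\in[0,1]^N\times[0,1]^N$ with $|\nu|\leq1$ such that
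\begin{enumerate}
 \item $y_i+y_l\geq1$ whenever $d(p_i,p_l)\geq3\ell$;
 \item $y_i\leq|\nu|$ for at least one $i$, and for every $i$ with $\nu_i>0$.
\end{enumerate}

\begin{lem}\label{lem:connected}
$X_\Sigma$ is globally Lipschitz $j$-connected for all $j$, with a constant depending only on $j$.
\end{lem}

\begin{proof}
Let $f=(y,\nu):S^j\to X_\Sigma$ be $\lambda$-Lipschitz, $\lambda>0$. On the open unit ball let $s(z):=\dist(z,S^j)$. Take a Whitney partition of unity $(\psi_a)$ and points $z_a\in S^j$ such that $\sum_a\|\nabla\psi_a\|\leq c_j/s$, and $\|z-z_a\|\leq c_js(z)$ whenever $\psi_a(z)>0$. Choose $i(a)$ with $y_{i(a)}(z_a)\leq|\nu(z_a)|$. With $e_i$ the standard basis vectors, set
\begin{equation*}
 (\bar y,\bar\nu)(z):=\sum_a\psi_a(z)\big[f(z_a)+\big(0,\,2c_j\lambda s(z)\,e_{i(a)}\big)\big].
\end{equation*}
This map extends $f$ continuously. The brackets that matter at $z$ differ from one another by $\lesssim\lambda s(z)$, and $\sum\nabla\psi_a=0$. Hence its Lipschitz constant is $\lesssim\lambda$.

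Condition (i) is convex, so $\bar y$ satisfies it. If $\bar\nu_i(z)>0$, then the $\lambda$-Lipschitz function $y_i-|\nu|$ on $S^j$ is non-positive at some $z_a$ with $\psi_a(z)>0$. It is thus at most $2c_j\lambda s(z)$ at all such points, and averaging gives $\bar y_i(z)\leq|\bar\nu(z)|$. As $\bar\nu(z)\neq0$, condition (ii) holds. Finally, replace $\bar\nu$ by $\bar\nu/\max\{1,|\bar\nu|\}$. This at most doubles the Lipschitz constant, and it preserves (ii) because $\bar y_i\leq1$.
\end{proof}

Define $\iota:\Sigma\to X_\Sigma$ by $\iota(p):=(y(p),0)$, where $y_i(p):=\min\{1,(d(p,p_i)/\ell-1)_+\}$. This map is $1/\ell$-Lipschitz, so the cycle $T:=\iota_\#\cur{\Sigma}$ satisfies
\begin{equation}\label{eq:upper}
 \M(T)\leq\ell^{-k}\vol(\Sigma),\qquad D:=\diam(\spt T)\leq1.
\end{equation}
To bound its filling volume we use the volume cocycle, as in the Gromov--Thurston estimate for the simplicial volume.

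\begin{lem}\label{lem:cocycle}
$\Fill_{X_\Sigma}(T)\gtrsim\vol(\Sigma)$.
\end{lem}

\begin{proof}
Let $\mathcal K\subset\R^N$ be the union of those faces of the standard simplex whose vertices correspond to points $p_i$ at mutual distances less than $3\ell$. If $i_0,\dots,i_k$ span a face of $\mathcal K$, then $p_{i_0},\dots,p_{i_k}$ span a geodesic simplex in a convex ball of $\Sigma$. Let $\omega(i_0,\dots,i_k)$ be its signed volume, and let $\omega:=0$ on all other tuples. Then $\omega$ is an alternating cocycle on $\mathcal K$, and $|\omega|\lesssim1$ because $k\geq2$. In the coordinates $\xi_i$ of $\R^N$ put
\begin{equation*}
 \Omega:=\sum_{i_0,\dots,i_k}\omega(i_0,\dots,i_k)\,\xi_{i_0}\,d\xi_{i_1}\wedge\dots\wedge d\xi_{i_k}.
\end{equation*}
We need three properties of this form. First, on each face of $\mathcal K$ the cocycle $\omega$ is a coboundary and $\sum d\xi_i=0$, so $d\Omega$ vanishes on that face. Hence $Z(\Omega)=0$ whenever $Z$ bounds an integral current in $\mathcal K$. Second, let $b:\Sigma\to\mathcal K$ be given by barycentric coordinates. Then $b_\#\cur{\Sigma}(\Omega)$ is the sum of the values of $\omega$ on the oriented $k$-simplices of $\Sigma$, which is $\vol(\Sigma)$. Third, at points of $\mathcal K$ we have $|\Omega(v_1,\dots,v_k)|\lesssim|v_1|\cdots|v_k|$. By the representation of mass \cite[Lemma 9.2 and Theorem 9.5]{AK} and John's theorem in the tangent planes, this gives $|Z(\Omega)|\lesssim\M(Z)$ for $Z\in\I_k(\mathcal K)$. Here mass refers to the $\ell^1$-metric, and the constant is independent of $N$.

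On $U:=X_\Sigma\cap\{|\nu|\leq\frac14\}$ define
\begin{equation*}
 \zeta_i(y):=\frac{(\frac12-y_i)_+}{\sum_l(\frac12-y_l)_+},\qquad\phi(y,\nu):=\frac{\nu+(\frac18-|\nu|)_+\,\zeta(y)}{\max\{|\nu|,\frac18\}}.
\end{equation*}
By (ii), the first denominator is at least $\frac14$, and $\phi_i>0$ implies $y_i<\frac12$. By (i), $\phi$ is therefore a Lipschitz map $U\to\mathcal K$. If $b_i(p)>0$, then $y_i(p)=0$. So the linear homotopy from $b$ to $\phi\circ\iota$ stays in $\mathcal K$, and $\phi_\#T(\Omega)=\vol(\Sigma)$.

Let $S$ be a filling of $T$ in $X_\Sigma$. For almost every $t\in(\frac18,\frac14)$ the cycle
\begin{equation*}
 Z_t:=-\langle S,|\nu|,t\rangle=T-\partial(S\rstr\{|\nu|\leq t\})
\end{equation*}
is homologous to $T$ in $U$. On its support $\phi=\nu/t$ is $8$-Lipschitz. Thus $\vol(\Sigma)=\phi_\#Z_t(\Omega)\lesssim\M(Z_t)$, and integration over $t$ completes the proof.
\end{proof}

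By \eqref{eq:upper} and the choice of $\Sigma$ we have $D\log^k(e+\M(T)/D^k)\lesssim\log^k(e+\M(T))\lesssim\ell^k$. Lemma~\ref{lem:cocycle} and \eqref{eq:upper} now give
\begin{equation}\label{eq:final}
 \Fill_{X_\Sigma}(T)\gtrsim\ell^k\M(T)\gtrsim D\,\M(T)\Big[\ell^k+\log^k\Big(e+\frac{\M(T)}{D^k}\Big)\Big].
\end{equation}
The inequality between the outer terms is invariant under rescaling of $X_\Sigma$.

For each $k\geq2$ choose a sequence of manifolds $\Sigma$ as above with $\ell\to\infty$. Enumerate all the resulting spaces $X_\Sigma$, rescale the $n$-th by $2^{-n}$, and let $X$ be their product with the supremum metric. Then $X$ is compact. By Lemma~\ref{lem:connected}, applied to each coordinate, it is globally Lipschitz $j$-connected for all $j$. Each factor embeds isometrically as a $1$-Lipschitz retract, so \eqref{eq:final} gives cycles $T_m$ in $X$ with $D_m\to0$ and with the asserted lower bound. Since $\ell\to\infty$, comparison of \eqref{eq:final} with \eqref{eq:logcone} shows that $\M(T_m)/D_m^k\to\infty$. The last assertion of the theorem follows with Corollary~\ref{cor:LC}. \qed

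\medskip

Before rescaling, these cycles satisfy $\Fill_\infty(T)\lesssim\M(T)$. If \eqref{eq:distortion} held in $X$ with a power $a\geq0$ in place of $k+1$, it would give $\Fill_{X_\Sigma}(T)\lesssim\M(T)\log^a(e+\M(T))\lesssim\ell^a\M(T)$. By \eqref{eq:final} this forces $a\geq k$, as stated in the introduction.

\section{Applications}\label{sec:applications}
The following arguments are those of \cite[Section 6]{We2}, with Theorem~\ref{thm:main} as the new input.

\begin{thm}\label{thm:compact}
Let $X$ be a compact metric space satisfying (a) or (b). Then every bounded sequence in $\I_k(X)$ has a subsequence $(T_m)$ with $\mathcal F(T-T_m)\to0$ for some $T\in\I_k(X)$. If the $T_m$ are cycles, then $T_m$ is homologous to $T$ for all large $m$.
\end{thm}

\begin{proof}
By the compactness and closure theorems \cite[Theorems 5.2 and 8.5]{AK}, a subsequence converges weakly to an integral current $T$. Theorem~\ref{thm:main} gives flat convergence. For cycles it also shows that $\Fill_X(T-T_m)$ is finite for large $m$.
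\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homology}]
Apply Theorem~\ref{thm:compact} to a mass minimizing sequence in a given class. The limit lies in the same class, and it has least mass because mass is lower semicontinuous. By the same theorem, no bounded sequence of cycles can represent pairwise distinct classes. This proves the second assertion.
\end{proof}

\end{document}
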